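\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fc}{\mathfrak c}
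\newcommand{\fe}{\mathfrak e}
\newcommand{\jb}{\langle b\rangle}
\begin{document}

\title{The optimal constant in P\'olya's inequality\\ for hyperbolic spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, asymptotically as $d\to\infty$ and uniformly in $s>0$, the best constant in the inequality
\[
N_\Omega\Bigl(\frac{(d-1)^2\kappa^2}{4}+s^2\Bigr)\le \mathcal P\,\frac{\omega_d}{(2\pi)^d}\Vol_\kappa(\Omega)\,s^d
\]
for the Dirichlet counting function of an arbitrary open set of finite volume in $\mathbb H^d_\kappa$. We prove that
\[
1-\mathcal P=(1+o(1))\bigl(1-\Psi(d^{3/2}\kappa/s)\bigr),
\]
where $\Psi$ is the Laplace transform of the area under a Brownian excursion. Large geodesic balls are asymptotically extremal at every energy. Thus, in all sufficiently large dimensions, Laptev's shifted P\'olya inequality holds with an asymptotically optimal remainder.
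\end{abstract}

\section{Introduction}

For an open set $\Omega$ of finite volume, let $N_\Omega(\lambda)$ be the number of Dirichlet eigenvalues $\lambda_k(\Omega)\le\lambda$. Put $C_d=\omega_d(2\pi)^{-d}$, where $\omega_d$ is the volume of the Euclidean unit ball. In $\R^d$, Weyl's law reads $N_\Omega(\lambda)\sim C_d|\Omega|\lambda^{d/2}$. P\'olya conjectured that the right side is always an upper bound, and proved this for tiling domains \cite{Polya}. The Berezin--Li--Yau inequality \cite{LiYau} gives the bound up to the factor $(1+2/d)^{d/2}$; see \cite{WX} for recent improvements. Filonov, Levitin, Polterovich and Sher \cite{FLPS} settled the case of balls, and Tang and Wang \cite{TW} that of bounded simply connected planar domains.

On the hyperbolic space $\mathbb H^d_\kappa$ of curvature $-\kappa^2$, the spectrum begins at $\rho_{d,\kappa}^2=(d-1)^2\kappa^2/4$. The corresponding conjecture is due to Laptev; see \cite{ILW,DZ}.

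\begin{conjecture}\label{conj}
For every open $\Omega\subset\mathbb H^d_\kappa$ of finite volume and every $s>0$,
\[
N_\Omega(\rho_{d,\kappa}^2+s^2)\le C_d\Vol_\kappa(\Omega)s^d .
\]
\end{conjecture}

Ilyin, Laptev and Weinmann \cite{ILW} proved this up to a factor of about $1.456\,(1+2/d)^{d/2}$. The work closest to ours is that of Dai and Zhao \cite{DZ}. They proved the conjecture for geodesic balls in every dimension, with a positive remainder.

Every set in $\mathbb H^d_\kappa$ has perimeter at least $(d-1)\kappa$ times its volume. One may therefore expect a remainder proportional to the volume for all sets, and ask for its optimal size at a given energy. We answer this question in large dimensions. Let $-a_1>-a_2>\cdots$ be the zeros of the Airy function, and set
\begin{equation}\label{Psi}
\Psi(\alpha)=\sqrt{2\pi}\,\alpha\sum_{i\ge1}\exp\bigl(-2^{-1/3}a_i\alpha^{2/3}\bigr),\qquad \alpha>0 .
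\end{equation}
This is the Laplace transform of the area under a standard Brownian excursion \cite{Louchard}. It decreases from $1$ to $0$, and $1-\Psi(\alpha)\sim\sqrt{\pi/8}\,\alpha$ as $\alpha\to0$.

\begin{theorem}\label{main}
For every $\varepsilon\in(0,1)$ there is $d_0$ with the following property. Let $d\ge d_0$, let $\kappa,s>0$, and put $\alpha=d^{3/2}\kappa/s$. Then every open set $\Omega\subset\mathbb H^d_\kappa$ of finite volume satisfies
\begin{equation}\label{upper}
N_\Omega(\rho_{d,\kappa}^2+s^2)\le\bigl[1-(1-\varepsilon)(1-\Psi(\alpha))\bigr]\,C_d\Vol_\kappa(\Omega)s^d ,
\end{equation}
while geodesic balls satisfy
\begin{equation}\label{lower}
\liminf_{R\to\infty}\frac{N_{B_R}(\rho_{d,\kappa}^2+s^2)}{C_d\Vol_\kappa(B_R)s^d}\ge1-(1+\varepsilon)(1-\Psi(\alpha)).
\end{equation}
\end{theorem}

The threshold $d_0$ does not depend on the set, the curvature or the energy. The theorem gives the optimal second term when $s\gg d^{3/2}\kappa$. It also describes the whole transition at $s\asymp d^{3/2}\kappa$, where the best constant drops from $1$ to $0$.

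\begin{corollary}\label{cor}
Let $d\ge d_0$. Put $s_k=(\lambda_k(\Omega)-\rho_{d,\kappa}^2)^{1/2}$ and $\alpha_k=d^{3/2}\kappa/s_k$. Then
\[
s_k\ge2\pi\Bigl(\frac{k}{\omega_d\Vol_\kappa(\Omega)}\Bigr)^{1/d}+(1-\varepsilon)\,\kappa\sqrt d\ \frac{1-\Psi(\alpha_k)}{\alpha_k},\qquad k\ge1 .
\]
\end{corollary}

We do not compute $d_0$, and we do not settle Conjecture~\ref{conj} in small dimensions, where the theorem of \cite{DZ} is not covered by ours. Small hyperbolic sets approximate Euclidean ones, so the conjecture in a given dimension contains P\'olya's conjecture in that dimension.

The proof replaces the radial phase of \cite{DZ,FLPS} by a matrix phase, obtained by sweeping the set with hyperplanes. Its errors are bounded by a heat content, with no logarithmic loss. In large dimension a set varies slowly along four random directions. These variables can then be frozen, and the counting function is replaced by a Riesz mean of order two. Sparse obstacles are an exception, but they lower the count by much more than their volume. After passing to a finite barrier, we apply the inequality of Laptev and Weidl \cite{LW} in the remaining horizontal variables. The function $\Psi$ appears when a Brownian loop in the vertical variable is charged to its lowest point.

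Matrix Pr\"ufer phases are classical \cite{Atkinson,SU}. The reduction to operator-valued potentials comes from \cite{LW} and was used in hyperbolic space in \cite{ILW}. The finite-rank cutoff in Section~\ref{sec:freeze} is a quasicentral approximate unit, as in \cite{Voiculescu}.

Section~\ref{sec:prelim} contains the abstract counting estimates. Section~\ref{sec:flat} treats a Euclidean operator with a bounded vertical potential. Section~\ref{sec:hyp} proves Theorem~\ref{main} and its corollary.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Conventions and known inequalities}

We write $\ind$ for the maximal dimension of a subspace on which a form is negative. It is subadditive. We put $\langle h\rangle=(1+h^2)^{1/2}$, $E_\pm=\max(\pm E,0)$, and $Q^\perp=1-Q$ for a projection $Q$.

For a potential $V$ on $\R^n$ with values in compact self-adjoint operators,
\begin{align}
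\tr(-\Delta-V)_-^2&\le L^{\rm cl}_{2,n}\int\tr V_+^{2+n/2},\label{LW}\\
\ind(-\Delta-V)&\le10.332\,C_n\int\tr V_+^{n/2}\qquad(n\ge3).\label{FLS}
\end{align}
See \cite{LW} and \cite{FLS}, respectively. Here $L^{\rm cl}_{2,n}$ is the semiclassical constant, so that $C_4L^{\rm cl}_{2,n}=C_{n+4}$.

Let $\omega$ be the Brownian bridge from $0$ to $0$ of duration $1/2$ with generator $\partial_r^2$. Then
\begin{equation}\label{bridge}
\Psi(\alpha)=\E\exp\Bigl(-2\alpha\int_0^{1/2}(\omega-\min\omega)\Bigr).
\end{equation}
To see this, write the heat trace at time $1/2$ of the Dirichlet operator $-\partial_r^2+2\alpha r$ on $\R_+$ by the Feynman--Kac formula. Then integrate over $r+\min\omega$ in place of the starting point $r$. The slope of $\Psi$ at $0$ is $\E\min\omega=-\sqrt{\pi/8}$.

\subsection{A phase estimate}

For a form $A$ and a finite-rank operator $\bu$, we write $A[\bu]=\sum_iA[\bu e_i]$, with $(e_i)$ an orthonormal basis.

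\begin{lemma}\label{phase}
For $t$ in a compact interval, let $\frac12\le S(t)\le1$ be operators on a Hilbert space $\mathcal H$, and let $A_t$ be Hermitian forms on a dense subspace $\mathcal H_1$. Assume that both have bounded measurable matrix elements. Let $F(t):\mathcal H'\to\mathcal H$ be Lipschitz in Hilbert--Schmidt norm and vanish on a fixed infinite-dimensional subspace. Suppose that
\begin{equation}\label{frame}
2|\tr F'^*\bu|-A_t[\bu]-\|FF^*\bu\|_\HS^2\le e(t)
\end{equation}
for all finite-rank $\bu:\mathcal H'\to\mathcal H_1$ with $\|F^*\bu\|\le1$. Then, with Dirichlet conditions at the endpoints,
\[
\pi\ind\int\bigl(\langle u',Su'\rangle+A_t[u]\bigr)dt\le\int\bigl(\tr F^*S^{-1}F+e\bigr)dt .
\]
\end{lemma}

The index is taken over functions with values in finite-dimensional subspaces of $\mathcal H_1$. These are dense in the applications below.

\begin{proof}
First let $\dim\mathcal H<\infty$, and suppose that $Y=FF^*$ is invertible. Solve $\Xi'=S^{-1}\Pi$, $\Pi'=A\Xi$, with $\Xi=0$ and $\Pi=1$ at the left endpoint. Since $\Xi^*\Pi=\Pi^*\Xi$, the matrices $N_\pm=\Pi\pm iY\Xi$ are invertible and $Y^{-1/2}N_+N_-^{-1}Y^{1/2}$ is unitary.

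This unitary has the eigenvalue $1$ exactly on a copy of $\ker\Xi$. Its eigenvalues pass through $1$ counterclockwise, because $S>0$. Let $\theta$ be half the continuous argument of its determinant. The Morse index theorem gives $\pi\ind\le\int\theta'$; see \cite[Chapter~10]{Atkinson}. Measurable coefficients are handled by approximation.

Now
\[
N_\pm'=(A+YS^{-1}Y\pm iY')\Xi\pm iYS^{-1}N_\pm .
\]
The matrices $G_\pm=\Xi N_\pm^{-1}$ satisfy $G_-=G_+^*$ and $-\operatorname{Im}G_+=G_\pm YG_\pm^*$. With $\bu_\pm=G_\pm F$ we obtain
\[
\theta'=\tr F^*S^{-1}F+\tfrac12\sum_\pm\bigl(2\operatorname{Re}\tr F'^*\bu_\pm-(A+YS^{-1}Y)[\bu_\pm]\bigr).
\]
The operators $C=F^*\bu_\pm$ satisfy $CC^*=\mp\operatorname{Im}C$, so they are contractions. Since $S^{-1}\ge1$, the claim follows.

If $Y$ is singular, add to $F$ a small multiple of a partial isometry from the common kernel onto $\mathcal H$. This preserves \eqref{frame}.

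In general, compress by finite-rank projections $P\to1$ with range in $\mathcal H_1$. This increases $e$ by at most $\|P^\perp F\|_\HS^2$, and $(PSP)^{-1}\le PS^{-1}P$ on $\Ran P$.
\end{proof}

\subsection{Evanescent modes and commutators}

Write $x=(t,z)\in\R\times\R^3$. Let $\beta$ be self-adjoint and bounded below on a Hilbert space $\cK$. On $L^2(\R^3;\cK)$ put
\[
a=-\Delta_z+\beta,\qquad y=\sqrt{a_-},\qquad\Phi=\one_{a>0},\qquad\nu=1+\beta_- .
\]
For functions $v(t)$ and operators $X(t)$, define
\[
\fe[v]=\int\bigl(\|\Phi v'\|^2+\|a_+^{1/2}v\|^2\bigr)dt,\qquad\fc(X)=\int\bigl\|X|a|^{-1/4}\bigr\|_\HS^2\,dt .
\]

A \emph{field} is an operator on $\cK$ depending on $x$. For a field $\mathcal B\ge0$ and $0<\delta\le1$, integration over the momentum dual to $z$ gives
\begin{equation}\label{fibre}
\int\tr\mathcal By\,dt=\pi C_4\int\tr\mathcal B\beta_-^2\,dx,\qquad
\fc(\mathcal B^{1/2}\one_{a\le\delta})\lesssim\int\tr\mathcal B\nu\one_{\beta\le\delta}\,dx .
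\end{equation}
The second bound gains a factor $\sqrt\delta$ if $\one_{a\le\delta}$ is replaced by $\one_{|a|\le\delta}$.

\begin{lemma}\label{evan}
For $\epsilon,\delta>0$,
\begin{align*}
\ind\Bigl(\epsilon\fe[v]-\int\|X\Phi v\|^2dt\Bigr)&\le\epsilon^{-1}\fc(X\Phi),\\
\ind\Bigl(\epsilon\fe[v]-\int\|\mathcal B^{1/2}\one_{a>\delta}v\|^2dt\Bigr)&\le C_{\epsilon,\delta}\int\tr\mathcal B^3\nu\,dx .
\end{align*}
\end{lemma}

\begin{proof}
Use the Birman--Schwinger principle. The first bound is the trace of the Birman--Schwinger operator, since $(-\partial_t^2+a)^{-1}(t,t)=\frac12a^{-1/2}$.

For the second, use the Lieb--Thirring trace inequality $\tr(\mathcal B^{1/2}g\mathcal B^{1/2})^3\le\tr\mathcal B^3g^3$ with $g=(-\partial_t^2+a)^{-1}\one_{a>\delta}$. The integral of $g^3$ over momenta in $\R^4$ is at most $C_\delta\nu$.
\end{proof}

\begin{lemma}\label{comm}
Let $P$ be a field of orthogonal projections, let $E=\one_{\beta\le1}$, and write $\|X\|^2=\int\|X\|_\HS^2dx$. Then $\fc([P,y])$ is bounded by a constant times
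\[
\|\nu^2\one_{\beta<0}PE^\perp\|^2+\int_1^\infty\Bigl(\|\nu^2E[P,e^{i\sigma\beta}]E\|^2+\sum_{l=1}^3\|\nu^2E(P(\cdot+\sigma e_l)-P)E\|^2\Bigr)\frac{d\sigma}{\sigma^{9/4}} .
\]
\end{lemma}

\begin{proof}
Take the Fourier transform of $P$ in $z$, and the spectral resolution of $\beta$ on both sides. The squared matrix element with momentum transfer $k$ between the spectral values $\beta$ and $\beta'$ then carries the weight
\[
\int_{\R^3}\bigl(\sqrt{a_-}-\sqrt{a'_-}\bigr)^2|a'|^{-1/2}d\xi,\qquad a=\beta+|\xi+k|^2,\quad a'=\beta'+|\xi|^2 .
\]
This weight vanishes if $\beta,\beta'\ge0$, and is always $\lesssim(\nu+\nu')^4$. Moreover,
\[
\bigl(\sqrt{a_-}-\sqrt{a_-'}\bigr)^2\le\min\bigl(|a-a'|,\,|a-a'|^2/|a'|\bigr)\le|a-a'|^{5/4}|a'|^{-1/4}.
\]
Hence the weight is $\lesssim(\nu+\nu')^4\min(1,|\beta-\beta'|+|k|)^{5/4}$. To conclude, use
\[
\min(1,|h|)^{5/4}\lesssim\int_1^\infty|e^{i\sigma h}-1|^2\sigma^{-9/4}d\sigma .\qedhere
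\]
\end{proof}

\subsection{A counting estimate for operator-valued potentials}

\begin{proposition}\label{master}
Let $\beta=\Lambda-\cG$, where $\Lambda\ge1$ and $\cG$ is bounded. Let $\cT(x)$ be bounded self-adjoint operators on a Hilbert space $\mathfrak h$. Let $U(x):\mathfrak h\to\cK$ be isometries with $\|\partial_lU\|\le C_0$, and suppose that $\one_{\beta<0}U$ is compactly supported and Lipschitz in Hilbert--Schmidt norm. Put
\[
P=UU^*,\qquad\mathbf D=U(U^*\cG U-\cT)U^*,\qquad Z_l=(\partial_lU)U^*\quad(0\le l\le3),
\]
where $\partial_0=\partial_t$. Then, with $C$ depending only on $C_0$,
\begin{align*}
\ind(-\Delta_x+\Lambda-\cT)\le{}&C_4\int\tr U^*\beta_-^2U\,dx+C\fc([P,y])\\
&+C\int\tr\Bigl(|\mathbf D|\cG^2+|\mathbf D|^3\nu+\sum_l(|Z_l|+|Z_l^*|)\nu^2\Bigr)dx .
\end{align*}
\end{proposition}

\begin{proof}
Put $v=Uu$, $F=U^*y^{1/2}$ and $S=1-\frac12U^*\Phi U$. Since $U\partial_lu=\partial_lv-Z_lv$,
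\begin{align*}
\|u'\|^2&\ge\langle u',Su'\rangle+\tfrac14\|\Phi v'\|^2-\tfrac12\|Z_0v\|^2,\\
\|\partial_lu\|^2&\ge\|\partial_lv\|^2-\epsilon\||Z_l^*|^{1/2}\partial_lv\|^2-\epsilon^{-1}\||Z_l|^{1/2}v\|^2\qquad(l\ge1).
\end{align*}
Let $\Pi=\one_{-\Delta_z\le2\nu}$. On $\Ran\Pi^\perp$ we have $a\ge-\Delta_z/2$. For small $\epsilon$, the contribution of $\Pi^\perp v$ to the middle terms is therefore at most $\frac14\|a_+^{1/2}v\|^2$. Also $\|yv\|^2=\|FF^*u\|^2+\|[P,y]v\|^2$. Thus the form is at least
\[
\int\bigl(\langle u',Su'\rangle-\|FF^*u\|^2+\||Z_0|^{1/2}v\|^2\bigr)dt+\tfrac14\fe[v]-C\sum_X\int\|Xv\|^2dt ,
\]
where $X$ runs over $[P,y]$, $|\mathbf D|^{1/2}$, $|Z_l|^{1/2}$, and $|Z_l^*|^{1/2}\partial_l\Pi$ with $l\ge1$.

For $X=|\mathbf D|^{1/2}$ and $X=|Z_l|^{1/2}$, split off $X\one_{a>1/2}$ and apply the second bound of Lemma~\ref{evan}. By \eqref{fibre} and the inequality $\nu\one_{\beta\le1/2}\lesssim\cG^2$, all remaining operators $X$ have $\fc(X)$ bounded by the asserted error. Their parts $X\Phi$ are removed by the first bound of Lemma~\ref{evan}.

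Apply Lemma~\ref{phase} to what is left. If $\bv=U\bu$, then $y^{1/2}\bv=F^*\bu$ is a contraction. Hence
\[
\|X\Phi^\perp\bv\|_\HS\le\|X|a|^{-1/4}\|_\HS,\qquad2|\tr F'^*\bu|\le\tr y|Z_0^*|+\||Z_0|^{1/2}\bv\|_\HS^2 .
\]
Finally, $S^{-1}\le1+U^*\Phi U$ and $\Phi Py^{1/2}=\Phi[P,y]\Phi^\perp|a|^{-1/4}$. Therefore
\[
\int\tr F^*S^{-1}F\,dt\le\int\tr Py\,dt+\fc([P,y]),
\]
and \eqref{fibre} completes the proof.
\end{proof}

\section{The flat problem with a vertical potential}\label{sec:flat}

Write points of $\R^d$ as $(X,r)\in\R^{d-1}\times\R$. Let $q(r)$ be measurable with $|q|\le L$. Let $\Omega$ be a nonempty bounded open set with $|\partial\Omega|=0$, and let $N$ be the index of $-\Delta+q-d$ on $C_c^\infty(\Omega)$. Put
\[
\varrho(r)=C_d(d-q(r))^{d/2},\qquad\osc(r)=\sup_h\frac{|q(r+h)-q(r)|}{\langle h\rangle^3}.
\]
Let $\omega_*$ be the minimum of the bridge $\omega$ over an independent Poisson set of times of rate $M$, with $\omega_*=0$ if that set is empty. Define
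\[
\Theta_M(r)=\E\exp\Bigl(-\int_0^{1/2}\bigl(q(r+\omega-\omega_*)-q(r)\bigr)\Bigr).
\]

\begin{proposition}\label{flat}
Given $L$ and $\varepsilon>0$, for every sufficiently large $M$ and all $d\ge d_0(L,\varepsilon,M)$,
\[
N\le\int_\Omega\varrho\,(\Theta_M+\varepsilon\osc).
\]
\end{proposition}

Throughout this section $d$ is large. Implicit constants may depend on $L$, but never on $d$, $q$ or $\Omega$.

\subsection{Heat content and trace estimates}

Let $\chi$ and $\chi_K$ be the indicators of $\Omega$ and of its complement $K$. Put
\[
m=e^\Delta\chi,\qquad\Gamma=\int\chi(1-m)\asymp\int|\hat\chi(k)|^2\min(1,|k|^2)\,dk,\qquad\varpi=C_dd^{d/2}.
\]
Then $\int|\chi-m|=2\Gamma$, $|\nabla m|\le1$, and $\int(|\nabla m|^2+|\Delta m|^2)\lesssim\Gamma$.

A \emph{profile} is a smooth function of $m$ with values in $[0,1]$ that is constant near $m=0$ and near $m=1$. Its gradient is supported in a set of measure $\lesssim\Gamma$. We fix a profile $j$ with $j=0$ for $m\le1/4$ and $j=1$ for $m\ge1/2$. Then $\int(|\chi-j|+|\nabla j|)\lesssim\Gamma$, and so
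\begin{equation}\label{transl}
\int|\chi(\cdot+h)-\chi|\lesssim(1+|h|)\Gamma .
\end{equation}

Rotate $\R^{d-1}$ uniformly at random, and write $X=(x,w')$ with $x\in\R^4$. Put $w=(w',r)$. On $L^2(\R^{d-4}_w)$ let
\[
b=-\Delta_w+q-d,\qquad Q_R=\one_{b\le R}.
\]
Functions on $\R^d$ are regarded as fields of multiplication operators. We use the normalized trace and norms
\[
\tau(X)=\frac1{\varpi\Gamma}\,\E\int\tr X(x)\,dx,\qquad\|X\|_p=\tau(|X|^p)^{1/p}.
\]
For operators on $L^2(\R^{d-1}_{z,w})$ depending on $t$, we use the same notation with $dt$ in place of $dx$. The free count is
\[
\mathcal W=C_4\varpi\Gamma\,\tau(\chi b_-^2)=\tr\chi\one_{-\Delta+q<d}.
\]

Let $\fB$ be the class of fields $X=Q_RXQ_R$, with $R$ fixed, such that $\|\jb^nX\jb^n\|_p\lesssim1$ for all $n\ge0$ and $1\le p<\infty$. If some $\jb^{-n}X\jb^{-n}$ has operator norm $\lesssim1$, it suffices to check $p=1$; this follows by dyadic decomposition in $\jb$.

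\begin{lemma}\label{basic}
The following hold, with constants depending on $n$, $R$ and the profile.
\begin{enumerate}
\item[(a)] $\|\jb^nQ_Rf\|_2^2\lesssim\Gamma^{-1}\E\int|f|^2$. If $|f|\lesssim1$ and $\E\int|f|\lesssim\Gamma$, then $Q_RfQ_R\in\fB$.
\item[(b)] For a profile $f$, we have $\|[f,b]Q_R\jb^n\|_2\lesssim1$ and $Q_R[f,b]Q_R\in\fB$. Moreover, $\|Q_{R'}^\perp fQ_R\jb^n\|_2\lesssim(R'-R)^{-1}$ for $R'\ge R+1$.
\item[(c)] If $|f|\le1$, and $f$ vanishes outside $\Omega\cap\{m<\theta\}$ or outside $K\cap\{m>1-\theta\}$, then $\|\jb^nQ_RfQ_R\jb^n\|_2\to0$ as $\theta\to0$, uniformly in all other data.
\item[(d)] If $\int|f-\chi|^2\lesssim\Gamma$, then $\|Q_R(f(x+h)-f(x))Q_R\|_2^2\lesssim|h|^2/d$.
\item[(e)] If $\int|f|^2\lesssim\Gamma$, then $\|\jb^nQ_0(\partial_tf)Q_1^\perp b^{-1/2}\|_2^2\lesssim1/d$.
\item[(f)] $\|[\chi,b_-]\|_2\asymp1$.
\end{enumerate}
In (c)--(e), the function $f$ does not depend on the rotation.
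\end{lemma}

\begin{proof}
Let $\xi$ and $p$ be dual to $w'$ and $r$, and put $e(\xi)=d-|\xi|^2$. For fixed $\xi$ we have $b=\mathsf h-e$, where $\mathsf h=-\partial_r^2+q$. Hence $Q_R\jb^n$ is the product of
\[
g=(1+e_+)^{n+1}\one_{e\ge-R-L}\,(1+p^2)^{-1}
\]
and a bounded operator. We measure sets of momenta with the usual powers of $2\pi$. For $e_0\ge0$, the set $\{e>e_0\}$ has measure $\lesssim\varpi e^{-e_0/4}$. Therefore $\int g^2\lesssim\varpi$, and $\int g^2|u\cdot(\xi,p)|^2\lesssim\varpi$ for every unit vector $u$. This proves (a).

It also gives the first bound in (b), since $[f,b]=\Delta_wf+2\nabla_wf\cdot\nabla_w$. Inserting the indicator of the support of $\nabla f$ gives the trace norm bound. The last bound in (b) follows by dividing matrix elements by the spectral gap.

The identity $e(\xi)+e(\xi+k')=2e(\xi+k'/2)-|k'|^2/2$ gives $(g^2*g^2)(k_w)\lesssim\varpi(1+|k_w|^2)^{-2}$. Thus
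\[
\|\jb^nQ_RfQ_R\jb^n\|_2^2\lesssim\Gamma^{-1}\E\int|\hat f(k)|^2(1+|k_w|^2)^{-2}dk .
\]
For a random rotation,
\begin{equation}\label{rot}
\E\frac1{1+|k_w|^2}\lesssim\frac1{1+|k|^2},\qquad\E\frac{|k_x|^2}{1+|k_{w'}|^2}\lesssim\frac{\min(1,|k|^2)}d .
\end{equation}
This proves (d). In (c), with $\theta\le1/2$, we have $\int|f|^2\le2\Gamma$ and $\int|\hat f|^2e^{-|k|^2}\le2\theta\Gamma$. So (c) follows as well.

For (e), note that $Q_1^\perp b^{-1}\lesssim(1+e_-)^{-1}$. Since $e(\xi+k')=e(\xi)-2\xi\cdot k'-|k'|^2$, Chebyshev's inequality gives
\[
\int\frac{g(\xi,p)^2}{1+e(\xi+k')_-}\lesssim\frac\varpi{1+|k'|^2}.
\]
Now apply \eqref{rot}.

The upper bound in (f) follows from (a) and (b), because $b_-$ is a Lipschitz function of $b$. For the lower bound, let $p_e(r,r')$ be the kernel of $\one_{\mathsf h\le e}$. Two-sided heat kernel bounds give $e_0$ and $c>0$ with $p_{e_0}(r,r)\ge c$. For bounded $e$, the function $p_e(r,\cdot)$ is bounded in $H^1$. Hence there is $\delta>0$ such that, for $|r-r'|\le\delta$,
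\[
p_e\ge c/2\quad(e_0\le e\le e_0+2),\qquad\int_{-\infty}^{e_0}(p_e)_-\,de\le c/8 .
\]
For such $r,r'$, and for $e\in[e_0+1,e_0+2]$ and $e'\le e$, the kernel $P_e$ of $(e-\mathsf h)_+$ satisfies
\[
P_e+P_{e'}\gtrsim1,\qquad P_e-P_{e'}\gtrsim\min(1,e-e').
\]

Take the Fourier transform in $X$. The kernel of $[\chi,b_-]$ becomes $\hat\chi(k,r)P_e-P_{e'}\hat\chi(k,r')$, where $e=e(\xi)$ and $e'=e(\xi+k_{w'})$. Restrict to those $\xi$ with $e$ in the above range and $2\xi\cdot k_{w'}\ge|k_{w'}|$. They form a set of measure $\gtrsim\varpi$. After symmetrization in $r,r'$, the square of the kernel is
\[
\gtrsim|\hat\chi(k,r)-\hat\chi(k,r')|^2+\min(1,|k_{w'}|^2)\,|\hat\chi(k,r)|^2 .
\]
The expected integral of this expression over $k$ and $|r-r'|\le\delta$ is $\gtrsim\Gamma$.
\end{proof}

\subsection{Sparse obstacles}

For $0<\theta<1/2$ let $D=K\cap\{m>1-\theta\}$. Then $|D|\le2\Gamma$.

\begin{lemma}\label{dust}
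There is $C=C(L)$ with the following property. For every $\mu_0$, if $\theta$ is small enough and $d$ is large enough, then
\[
N\le\mathcal W+C\varpi\Gamma-\mu_0\varpi|D| .
\]
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:prelim} with $\beta=b$. Let $\mu$ be large, and put
\[
\delta=\mu^{-4},\qquad R=\mu^9,\qquad\varphi=y^{-1/2}\one_{a<-\delta}.
\]
Choose a smooth function $0\le\vartheta\le1$, compactly supported in $D\setminus\overline\Omega$, with $\int\vartheta\ge|D|/2$. Choose $\psi\in C_c^\infty$ with $0\le\psi\le1$, $\psi=1$ near $\overline\Omega$, and $\psi\vartheta=0$. At the end we let $\psi\to\chi$ in $L^2$. Set
\[
F=\psi(y^{1/2}-\mu Q_R\vartheta\varphi),\qquad B=\mu\varphi\vartheta Q_R^\perp,\qquad v=\psi u .
\]
Since $\vartheta v=0$, we have $F^*u=(y^{1/2}+B)v$. The operator norms satisfy
\[
\|B\|\le\mu^2,\qquad\|y^{1/2}B\|\le\mu,\qquad\|\varphi B\|\le\mu^3 .
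\]

Let $X$ be the column with entries $[\chi,y]$ and $\mu\vartheta^{1/2}\one_{|a|\le\delta}$. Then
\begin{equation}\label{costX}
\E\fc(X)\lesssim\varpi\Gamma .
\end{equation}
For the second entry, use \eqref{fibre} and $\mu^2\sqrt\delta=1$. For the first, use Lemma~\ref{comm}. Indeed, $E[\chi,b]E\in\fB$ gives $\|\nu^2E[\chi,e^{i\sigma b}]E\|_2^2\lesssim\sigma$. The other terms are controlled by \eqref{transl} and Lemma~\ref{basic}(a),(b).

Lemma~\ref{basic} also gives, with constants independent of $\mu$,
\begin{equation}\label{small}
\|\varphi\vartheta\|_2+\|Q_R^\perp\chi y^{1/2}\|_2\lesssim1,\qquad\|yBa_+^{-1/2}\|_2^2\lesssim\frac{\mu^2}R,\qquad\|B'a_+^{-1/2}\|_2^2\lesssim\frac{\mu^2}d .
\end{equation}
By Lemma~\ref{basic}(c), both $\|Q_R\vartheta\varphi\|_2$ and $\tau((Q_R\vartheta Q_R)^3\nu)$ tend to $0$ as $\theta\to0$ with $\mu$ fixed.

Let $g=F^*\bu$ be a contraction and put $\bv=\psi\bu$. In Hilbert--Schmidt norms,
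\begin{align*}
\|y\bv\|^2&\le\|y^{1/2}g\|^2+2|\tr g^*yB\bv|+\|y^{1/2}B\bv\|^2,\\
\|Fg\|^2&\ge\|y^{1/2}g\|^2-\|\chi_Ky^{1/2}g\|^2-\|\vartheta^{1/2}Q_R^\perp\chi y^{1/2}g\|^2-\mu^2\|\vartheta^{1/2}\varphi g\|^2 .
\end{align*}
The second line uses $\psi\ge\chi$ and $\vartheta\chi=0$. We also have the identities
\begin{align*}
\chi_Ky^{1/2}g&=-[\chi,y]\bv+y\chi_K\bv+\chi_Ky^{1/2}B\bv,\\
\vartheta^{1/2}\varphi g&=\vartheta^{1/2}\bigl(\varphi B-\one_{|a|\le\delta}-Q_R\one_{a>\delta}-Q_R^\perp\bigr)\bv,\\
X\bv&=Xy^{-1/2}g+X(1-y^{-1/2}B)\Phi\bv,\\
F'^*\bu&=B'\bv+(y^{1/2}+B)\psi'\chi_K\bu ,
\end{align*}
where $y^{-1/2}$ acts on $\{a<0\}$. The terms quadratic in $Q_R^\perp\bv$ that do not involve $X$ sum to at most
\[
C\mu^8\|Q_R^\perp\bv\|^2\le C\mu^{-1}\|a_+^{1/2}\bv\|^2 .
\]
The terms linear in $\bv$ are estimated by \eqref{small} and the Cauchy--Schwarz inequality.

It follows that \eqref{frame} holds, with $\E\int e\lesssim\varpi\Gamma$ for $d\ge\mu^2$, for the form
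\[
A_t[u]=\tfrac12\|a_+^{1/2}v\|^2-\|yv\|^2+\mathfrak r[v]+C'\|\chi_Ku\|^2 .
\]
Here $C'$ is a large constant, which may depend on all the data, and
\[
\mathfrak r[v]=C\|X(1-y^{-1/2}B)\Phi v\|^2+C\mu^2\|\vartheta^{1/2}Q_R\one_{a>\delta}v\|^2 .
\]

Take $S=1-\Phi/2$. On $C_c^\infty(\Omega)$ we have $v=u$, and the form of $-\Delta+q-d$ equals
\[
\int\bigl(\langle u',Su'\rangle+A_t[u]\bigr)dt+\Bigl(\tfrac12\fe[u]-\int\mathfrak r[u]\,dt\Bigr).
\]
For small $\theta$, the last bracket has expected index $\lesssim\varpi\Gamma$. This follows from Lemma~\ref{evan}, \eqref{costX} and $\|Ba_+^{-1/4}\|\le1$. Apply Lemma~\ref{phase} to the first part and let $\psi\to\chi$. Since $S^{-1}=1+\Phi$ and $\|\Phi\chi y^{1/2}\|_2\lesssim1$, we obtain for small $\theta$
\[
\pi N\le\pi\mathcal W+C\varpi\Gamma-2\mu\operatorname{Re}\E\int\tr(y^{1/2}\chi Q_R\vartheta\varphi)\,dt .
\]

As $j\vartheta=\vartheta$, the last trace equals
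\[
\tr\vartheta\one_{a<-\delta}-\tr(y^{1/2}jQ_R^\perp\vartheta\varphi)+\tr(y^{1/2}(\chi-j)Q_R\vartheta\varphi).
\]
For small $\theta$, the second and third terms contribute $O(\varpi\Gamma/\mu)$. The first contributes at least $c\varpi|D|$, by the bound $p_{e_0}(r,r)\ge c$ from the proof of Lemma~\ref{basic}. It remains to take $\mu$ large.
\end{proof}

\subsection{Freezing four variables}\label{sec:freeze}

Let $\Lambda\ge2$. Choose $h=h(b)$ such that $G=(\Lambda-h)^{1/2}$ is a smooth function of $b$, and
\[
h=b\ \ (b\le\Lambda-1),\qquad\Lambda-1\le h\le b\ \ (b\ge\Lambda-1),\qquad h=\Lambda\ \ (b\ge\Lambda+1).
\]
Define
\[
\mathcal A=C_4\varpi\Gamma\,\tau\bigl((\chi h\chi)_-^2\bigr),\qquad\mathcal D=\mathcal W-\mathcal A .
\]
Then
\begin{equation}\label{deficit}
c\varpi\Gamma\le\mathcal D\le C_\Lambda\varpi\Gamma ,
\end{equation}
with $c$ independent of $\Lambda$. The lower bound follows from $-h\le b_-$ and Lemma~\ref{basic}(f). For the upper bound, insert $\gamma=\chi b_-\chi$ into
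\begin{equation}\label{dual}
\tr H_-^2=\sup_{\gamma\ge0}\,(-2\tr\gamma H-\tr\gamma^2),
\end{equation}
and use $\|[\chi,b_-]\|_2\|[\chi,h]\|_2\le C_\Lambda$.

\begin{lemma}\label{freeze}
Given $\Lambda$ and $\varepsilon$, we have $N\le\mathcal A+\varepsilon\varpi\Gamma$ for all large $d$.
\end{lemma}

\begin{proof}
Consider any sequence of data with $d\to\infty$. Constants may now depend on $\Lambda$.

\emph{Step 1: a model operator.}
By Lemma~\ref{dust} and \eqref{deficit}, we can fix $\theta$ so that $N\le\mathcal A$ whenever $|D|\ge\varepsilon\Gamma$. So assume that $|D|<\varepsilon\Gamma$. Put
\[
\chi^\sharp=\chi+\one_D,\qquad Q=Q_{\Lambda+2},\qquad\mathfrak h=\Ran Q,\qquad\cT=G\chi^\sharp G .
\]
We claim that $N\le\ind(-\Delta_x+\Lambda-\cT)$. On a negative subspace we have $\|\nabla_xu\|^2+\Lambda\|u\|^2<\|Gu\|^2$. Tensor this subspace with $\mathbb C^4$, and let $\mathsf D$ be the Dirac operator in $x$. The function $f=(\mathsf D+i\sqrt\Lambda)u$ is supported in $\Omega$, and
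\[
\|f\|^2<\|G(-\Delta_x+\Lambda)^{-1/2}\chi^\sharp f\|^2 .
\]
The claim follows by taking adjoints and applying the Birman--Schwinger principle.

We have $\tr(G\chi G-\Lambda)_+^2=\tr(\chi h\chi)_-^2$. By convexity, replacing $\chi$ by $\chi^\sharp$ adds at most $2\tr\one_DG^4$. So it suffices to prove
\begin{equation}\label{goal}
\E\ind(-\Delta_x+\Lambda-\cT)\le C_4\varpi\Gamma\bigl(\tau((\cT-\Lambda)_+^2)+o(1)\bigr).
\end{equation}

\emph{Step 2: an approximate intertwiner.}
Put $J=QjQ$, $T=Q\chi^\sharp Q$, $\cK_0=\mathfrak h\oplus\mathfrak h$ and $\cG_0=G^2\oplus0$. Define
\[
U_0=\bigl(\sin\tfrac\pi2J,\ \cos\tfrac\pi2J\bigr):\mathfrak h\to\cK_0,\qquad W=\cG_0U_0-U_0\cT .
\]
Let $f$ be smooth with polynomially bounded derivatives. Fourier inversion of its divided difference gives, for large $n$,
\begin{equation}\label{doi}
[J,f(b)]=\iint e^{i\sigma b}\jb^n[J,b]\jb^ne^{i\sigma'b}\,k(\sigma,\sigma')\,d\sigma\,d\sigma' ,
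\end{equation}
where $k$ has an integrable first moment. Thus $[J,f(b)]\in\fB$. Also $T-J\in\fB$. By H\"older's inequality, $\fB$ is stable under multiplication by $J$, $T$, $f(b)$ and entire functions of $J$.

Let $\fF$ consist of the fields $X\in\fB$ with
\[
\lim_{\eta\to0}\limsup_{d\to\infty}\tau(\min(|X|,\eta))=0 .
\]
This condition says that $X$ is approximable in $\|\cdot\|_1$ by fields of bounded normalized rank. The class $\fF$ is linear, closed in $\fB$ under approximation in $\|\cdot\|_1$, and stable under the same multiplications. It contains every field of $\fB$ with $\tau(|X|^{2/3})\lesssim1$, and in particular all products of two elements of $\fB$. We shall use the inequality
\begin{equation}\label{UI}
\|X\|_1\le\tau(\min(|X|,\eta))+\|X\|_2^2/\eta .
\end{equation}

We claim that
\begin{equation}\label{W}
W\in\fB,\qquad W\cT\in\fF .
\end{equation}
Let $\fJ=\{X\in\fB:XGJ\in\fF\}$. The multipliers above commute modulo $\fB$, so $\fJ$ is stable under them on both sides.

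Let $X_0$ be one of $Q(\chi^\sharp-j)$, $Q[j,b]$ and $Q(j-j^2)$. Each of them satisfies $X_0=X_0f$ for a profile $f$ that vanishes near $m=1$. This is where the removal of $D$ is used. Now
\[
X_0QGJ=(X_0Q_R)(fGJ)+X_0Q_R^\perp fGJ .
\]
The factor $X_0Q_R$ is bounded in $\|\cdot\|_1$. The factor $fGJ=[f,G]jQ+GfjQ$ is bounded in $\|\cdot\|_2$. The last term is $O(1/R)$ in $\|\cdot\|_1$, by Lemma~\ref{basic}(b). Hence $X_0Q\in\fJ$.

Approximating \eqref{doi} by Riemann sums gives $[J,f(b)]\in\fJ$ for all $f$ as in \eqref{doi}. Next, $GjQ^\perp jG\in\fF$. Indeed, $GjQ^\perp Q_R=[G,j]Q^\perp Q_R\in\fB$ and $\|GjQ_R^\perp\|_2\lesssim1/R$. Therefore
\[
G(J-J^2)G=G(j-j^2)G+GjQ^\perp jG\in\fJ .
\]
Modulo $\fJ$, the two components of $W$ are $(1-J)\sin(\frac\pi2J)G^2$ and $-J\cos(\frac\pi2J)G^2$. Both are multiples of $(J-J^2)G^2$, so $W\in\fJ$. Since $\cT-GJG\in\fB$, this proves \eqref{W}.

Finally, $\partial_lU_0\in\fB$ and $\|\partial_lU_0\|_1\lesssim d^{-1/2}$, because $\E|\nabla_xj|\lesssim d^{-1/2}|\nabla j|$. Combining this with Lemma~\ref{basic}(d), we obtain the following fact. The increments of $U_0$, $\cT$ and $W$ over bounded displacements of $x$ lie in $\fB$ and tend to $0$ in $\|\cdot\|_2$.

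\emph{Step 3: a finite-rank correction.}
The self-adjoint field
\[
\Xi=-WU_0^*-U_0W^*+U_0U_0^*WU_0^*\in\fB
\]
satisfies $(\cG_0+\Xi)U_0=U_0\cT$.

Take a uniformly shifted grid of cubes of side $\ell$ in $\R^4$, with centres $x_i$, and include the shift in $\E$. Freezing a field at the centres does not change its normalized norms. Let $\pi_\Upsilon$ be a smooth cutoff, equal to $1$ for $\jb\le\Upsilon/2$ and to $0$ for $\jb\ge\Upsilon$. Put
\[
\tilde\Xi=\pi_\Upsilon\Xi\pi_\Upsilon,\qquad\Xi_i=\bigl(\tilde\Xi\,\one_{\eta<|\tilde\Xi|\le\Upsilon}\bigr)(x_i),\qquad\cG_i=\cG_0+\Xi_i .
\]
The normalized rank of $\Xi_i$ is $\lesssim1/\eta$. For an integer $I$, define
\[
\mathcal L_n=\sum_{l\le n}\cG_i^l\Ran\Xi_i,\qquad\mathcal X_i=\frac\pi{2I}\sum_{n=0}^{I-1}P_{\mathcal L_n},
\]
where $P_{\mathcal L_n}$ is the orthogonal projection onto $\mathcal L_n$. All these spaces lie in $\{\jb\le\Upsilon\}$.

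Let $\zeta(x)$ have bounded gradient, vanish on the faces of the cubes, and equal $1$ at distance more than $1$ from them. Let $\cK$ be the direct sum of $\cK_0$ and one further copy of $\cK_0$ for each cube, and let $\cG=\cG_0\oplus\bigoplus_i\cG_i$. On the $i$th cube put
\[
V=(\cos\zeta\mathcal X_i,\ \sin\zeta\mathcal X_i),\qquad U=VU_0 ,
\]
with the second component of $V$ in the $i$th copy. Then $U$ satisfies the hypotheses of Proposition~\ref{master}, with $C_0\lesssim1$. Moreover,
\[
W_U:=\cG U-U\cT=\mathcal EU_0+V\mathcal RU_0,\qquad\mathcal E=\cG V-V\cG_i,\qquad\mathcal R=\Xi_i-\Xi .
\]

We take limits in the order $d\to\infty$, $\ell\to\infty$, $I\to\infty$, $\eta\to0$, $\Upsilon\to\infty$. Put
\[
[X]_{n,p}=\Upsilon^n\|\jb^nX\jb^n\|_p .
\]
Call $X$ \emph{negligible} if $[X]_{n,p}\to0$ for all $n$ and all $p\ge1$. Call it \emph{weak} if $(1+[X]_{n,1})^n[X]_{n,p}\to0$ for all $n$ and all $p>1$. Both properties are preserved by multiplication with $U_0$, $\cT$, $V$ and their adjoints. For $V$, note that $\max(\jb,\Upsilon)$ commutes with $V$ and $\cG$, and dominates $\nu$ up to a constant.

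The operator $\mathcal E$ is supported in $\mathcal L_I$, which has normalized rank $\lesssim I/\eta$. The region where $\zeta\ne1$ occupies a fraction $O(1/\ell)$ of each cube. So $\partial_lV$, and the part of $\mathcal E$ in that region, are negligible.

Where $\zeta=1$ we have $\Xi_i\cos\mathcal X_i=0$, and hence
\[
\mathcal E=([\cG_i,\cos\mathcal X_i],\ [\cG_i,\sin\mathcal X_i]).
\]
The operator $\cG_i$ is block tridiagonal with respect to the chain $(\mathcal L_n)$. The eigenvalues of $\mathcal X_i$ on adjacent blocks differ by at most $\pi/2I$. It follows that, in operator norm,
\[
\|\mathcal E\|\lesssim\Upsilon/I,\qquad\|V^*\mathcal E\|\lesssim\Upsilon/I^2 .
\]
Thus this part of $\mathcal E$ is weak, and $V^*\mathcal E$ is negligible.

Next write $\mathcal R=\mathcal R_1+\mathcal R_2+\mathcal R_3$, where
\[
\mathcal R_1=\bigl(\tilde\Xi\one_{|\tilde\Xi|\le\Upsilon}-\Xi\bigr)(x_i),\qquad\mathcal R_2=-\bigl(\tilde\Xi\one_{|\tilde\Xi|\le\eta}\bigr)(x_i),\qquad\mathcal R_3=\Xi(x_i)-\Xi(x).
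\]
Since $\Xi\in\fB$, all weighted norms of $\mathcal R_1$ decay faster than any power of $\Upsilon$. So $\mathcal R_1$ is negligible. The other two terms are bounded in $\fB$ and tend to $0$ in $\|\cdot\|_2$, so they are weak.

We claim that $\mathcal RU_0\cT$ is negligible. In a product with an element of $\fB$, replacing $(U_0\cT)(x)$ by $(U_0\cT)(x_i)$ causes a negligible error, by Step 2 and the Cauchy--Schwarz inequality. As $\Xi U_0=-W$, the term $\mathcal R_3$ then gives $(W\cT)(x)-(W\cT)(x_i)$. The term $\mathcal R_2$ gives
\[
-\one_{|\tilde\Xi|\le\eta}\,\pi_\Upsilon\bigl(-W\cT\pi_\Upsilon+\Xi[\pi_\Upsilon,U_0\cT]\bigr)
\]
evaluated at $x_i$. By \eqref{W}, each of the two expressions is a contraction times an element of $\fF$ that does not depend on $\eta$. Each tends to $0$ in $\|\cdot\|_2$, and hence in $\|\cdot\|_1$ by \eqref{UI}. This proves the claim.

In summary, $W_U$ is a finite sum of weak fields, while $U^*W_U\cT$ and the fields $Z_l$ are negligible.

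\emph{Step 4: the errors in Proposition~\ref{master}.}
Put $\mathsf E=U^*W_U=U^*\cG U-\cT$. Taylor's formula for $(\cdot-\Lambda)_+^2$, applied in an eigenbasis of $\cT$, gives
\[
\tau(U^*\beta_-^2U)\le\tau((\cT-\Lambda)_+^2)+C\|\mathsf E\cT^2\|_1+\|W_U\|_2^2 .
\]
Also
\[
\tau(|\mathbf D|\cG^2)\le2\|\mathsf E\cT^2\|_1+2\|W_U\|_3^3 .
\]
These errors tend to $0$, as do $\tau(|\mathbf D|^3\nu)$ and the terms containing $Z_l$.

It remains to apply Lemma~\ref{comm}. The commutator $[\cG,P]=W_UU^*-UW_U^*$ is a finite sum of weak fields $X$. This controls the first term of that lemma. By Duhamel's formula and $\|[P,e^{i\sigma\beta}]\|\le2$,
\[
\|\nu^2[P,e^{i\sigma\beta}]\|_2^2\lesssim\sum_X\min\bigl(\sigma\|\nu^4X\|_1,\ \sigma^2\|\nu^2X\|_2^2\bigr)\le\sigma^{9/8}\sum_X\|\nu^4X\|_1^{7/8}\|\nu^2X\|_2^{1/4}.
\]
Similarly,
\[
\|\nu^2(P(\cdot+\sigma e_l)-P)\|_2^2\lesssim\sigma\|\nu^4(Z_l+Z_l^*)\|_1 .
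\]
Hence $\E\fc([P,y])=o(\varpi\Gamma)$, and \eqref{goal} follows.
\end{proof}

\subsection{Passing to a finite barrier}

For an open set $\cO\subset\R^d$, let $H_X$ be the Dirichlet operator $-\partial_r^2+q+M\chi_K$ on the vertical section of $\cO$ over $X$. Put
\[
\mathcal L=C_{d-1}\int_{\R^{d-1}}\tr(d-H_X)_+^{(d-1)/2}\,dX .
\]

\begin{lemma}\label{barrier}
Given $\varepsilon$, there are $C_\varepsilon$ and a bounded open set $\cO$ with $|\cO\setminus\Omega|+\operatorname{Per}(\cO)\le C_\varepsilon\Gamma$ such that
\[
\mathcal A\le\mathcal L+\varepsilon\mathcal D
\]
for every $M\ge1$ and all $\Lambda\ge\Lambda_0(\varepsilon,M)$.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $\Lambda$. Put $\gamma=(\chi h\chi)_-$ and $\mathfrak d=\mathcal D/(C_4\varpi\Gamma)$, so that $\mathfrak d\gtrsim1$. From $\tau(\gamma^2)=\tau(\gamma b_-)-\tau(\gamma h_+)$ we get
\[
\|\gamma-\chi b_-\chi\|_2^2+2\tau(\gamma h_+)=\tau((\chi b_-\chi)^2)-\tau(\gamma^2)\le\mathfrak d .
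\]
Consequently,
\begin{equation}\label{gamma}
\gamma=jb_-j+X,\qquad\|X\|_2\lesssim\mathfrak d^{1/2},\qquad\tau(\gamma Q_R^\perp)\le\mathfrak d/R\quad(0<R\le\Lambda-1).
\end{equation}

The composition of $m$ with the Gaussian quantile function is $1$-Lipschitz. Indeed, among sets of given Gaussian measure, a half-space has the largest barycentre. So for every $\eta<1/4$ there are profiles $f_0,f_1$ and a number $\eta'\in(0,\eta)$ such that
\[
f_0^2+f_1^2=1,\qquad f_1=1\ \ (m\ge\eta),\qquad f_1=0\ \ (m\le\eta'),
\]
and the gradients of $f_0$ and $f_1$ are bounded independently of $\eta$. By the coarea formula we can choose $\cO=\{m>\eta''\}$, with $\eta'/2<\eta''<\eta'$, so that $|\cO\setminus\Omega|+\operatorname{Per}(\cO)\le C_\eta\Gamma$.

Let $Q=Q_{\Lambda-1}$ and $v=Q\gamma^{1/2}$. Let $H(x)$ be the Dirichlet operator $b+M\chi_K$ on the section of $\cO$ over $x$. Insert $f_1vv^*f_1$ into \eqref{dual}. The IMS localization formula and $QbQ\le h$ give
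\[
\tau(H_-^2)\ge\tau(\gamma^2)-C\bigl(M\|\chi_Kv\|_2^2+\|\one_Zv\|_2^2+\|b_-^{1/2}f_0v\|_2^2\bigr),
\]
where $Z=\Omega\cap\{m<\eta\}$. We estimate the three errors in turn.

First, $\chi_Kv=-\chi_KQ^\perp\gamma^{1/2}$. Hence $\|\chi_Kv\|_2^2\le\mathfrak d/(\Lambda-1)$.

Second, $\one_Zj=0$. For $1\le R\le\Lambda-1$, \eqref{gamma} and Lemma~\ref{basic}(b) therefore give
\begin{align*}
\|\one_Zv\|_2^2&\lesssim\mathfrak d/R+\|Q_R^\perp jb_-^{1/2}\|_2^2+\|X\|_2\|Q_R\one_ZQ_R\|_2\\
&\lesssim\mathfrak d\,\bigl(R^{-1}+\|Q_R\one_ZQ_R\|_2\bigr).
\end{align*}

Third, $f_0v=f_0\one_Z\gamma^{1/2}-f_0Q^\perp\gamma^{1/2}$. By \eqref{gamma} and $\one_Zj=0$,
\begin{align*}
\|b_-^{1/2}f_0\one_Z\gamma^{1/2}\|_2^2&\le\|b_-^{1/2}f_0^2\one_Zb_-^{1/2}\|_2\,\|X\|_2,\\
\|b_-^{1/2}f_0Q^\perp\gamma^{1/2}\|_2^2&\le\|Q^\perp f_0b_-\|_2\,\|Q^\perp\gamma Q^\perp\|_2\le C_\eta\Lambda^{-1}\mathfrak d^{1/2}.
\end{align*}

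Choose $R$ large, then $\eta$ small by Lemma~\ref{basic}(c), and then $\Lambda$ large. The total error is then at most $\varepsilon\mathfrak d$. Finally, \eqref{LW} in the variables $w'$ gives $C_4\varpi\Gamma\,\tau(H_-^2)\le\mathcal L$.
\end{proof}

\subsection{Proof of Proposition~\ref{flat}}

Laplace inversion on the line $\operatorname{Re}t=1/2$ gives
\[
(1-E/d)_+^{(d-1)/2}=\int e^{-tE}\,d\mu(t).
\]
Here $\mu$ is a complex measure of total mass one. By Stirling's formula, $|d\mu|\lesssim\sqrt d\,|2t|^{-(d+1)/2}|dt|$. Put
\[
\varpi_1=C_{d-1}d^{(d-1)/2}=(1+o(1))\sqrt{2\pi}\,\varpi .
\]

We first note that, uniformly in $M$,
\begin{equation}\label{first}
|\Theta_M-1|\lesssim\osc,\qquad\Bigl|\mathcal W-\int_\Omega\varrho\Bigr|\lesssim\varpi\int_\Omega\osc .
\end{equation}
The first bound is immediate. For the second, the density of $\mathcal W$ is $\varpi_1\int e^{-t\mathsf h}(r,r)\,d\mu$. Compare $e^{-t\mathsf h/2}\delta_r$ in $L^2$ with the same vector for the constant potential $q(r)$. Duhamel's formula along the path $0\to1/4\to t/2$ gives
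\[
\bigl|e^{-t\mathsf h}(r,r)-(4\pi t)^{-1/2}e^{-tq(r)}\bigr|\lesssim|t|^4\osc(r).
\]
Integrating against $\mu$ proves \eqref{first}.

Now define
\[
\mathcal Z(t)=\int\tr e^{-tH_X}dX-(4\pi t)^{-1/2}\int_\cO e^{-t(q+M\chi_K)} .
\]
Then
\[
\mathcal L=C_d\int_\cO(d-q-M\chi_K)_+^{d/2}+\varpi_1\int\mathcal Z\,d\mu .
\]
The first term is at most $\int_{\Omega\cap\cO}\varrho+C\varpi e^{-M/2}|\cO\setminus\Omega|$.

By \eqref{LW} with $n=1$, the function $-t^{-3}\mathcal Z(t)$ is the Laplace transform of a nonnegative function supported in $[-L,\infty)$. So $|\mathcal Z(t)|\lesssim|t|^3|\mathcal Z(1/4)|$ for $1/4\le\operatorname{Re}t\le1$. The Feynman--Kac formula and \eqref{transl} give
\[
0\le-\mathcal Z(1/4)\lesssim\int_\cO\osc+M\Gamma+\operatorname{Per}(\cO).
\]
By Cauchy's estimate,
\[
\int\mathcal Z\,d\mu=\mathcal Z(1/2)+O\Bigl(d^{-1/2}\Bigl(\int_\Omega\osc+C_{\varepsilon,M}\Gamma\Bigr)\Bigr).
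\]

It remains to bound $\mathcal Z(1/2)$. The factor $\exp(-M\int\chi_K(r+\omega))$ in the Feynman--Kac formula is the probability that $r+\omega$ lies in $\Omega$ at all Poisson times. If there is at least one such time, this event and the Dirichlet condition force $r+\omega_*\in\Omega\cap\cO$. There is no such time with probability $e^{-M/2}$. Integrating over $r+\omega_*$ in place of $r$, we obtain
\[
\mathcal Z(1/2)\le(2\pi)^{-1/2}\int_{\Omega\cap\cO}e^{-q/2}(\Theta_M-1)+Ce^{-M/2}|\cO\setminus\Omega| .
\]
Moreover, $(2\pi)^{-1/2}\varpi_1e^{-q/2}=(1+o(1))\varrho$ uniformly. By \eqref{deficit} and \eqref{first}, for large $M$ and then large $d$,
\[
\mathcal L\le\mathcal L_1+\varepsilon\mathcal D,\qquad\mathcal L_1=\int_\Omega\varrho\,(\Theta_M+\varepsilon\osc).
\]

Choose $\Lambda$ by Lemma~\ref{barrier}, and then apply Lemma~\ref{freeze}. This gives
\[
\mathcal A\le\mathcal L_1+2\varepsilon(\mathcal W-\mathcal A),\qquad N\le\mathcal A+\varepsilon(\mathcal W-\mathcal A).
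\]
Since $\mathcal A\le\mathcal W$, it follows that $N\le\mathcal L_1+3\varepsilon|\mathcal W-\mathcal L_1|$. By \eqref{first}, the last term is $\lesssim\varepsilon\int_\Omega\varrho\osc$. Renaming $\varepsilon$ completes the proof. \qed

\section{The optimal constant in hyperbolic space}\label{sec:hyp}

By scaling we take $\kappa=1$. Put $n=d-1$ and $\sigma^2=s^2+1/4$. We use the half-space model with coordinates $(X,Y)$ and volume element $Y^{-d}\,dX\,dY$. The substitution $u=Y^{(d-2)/2}f$ shows that the number of eigenvalues strictly below $\rho_{d,1}^2+s^2$ is
\[
N^<=\ind\bigl(-\Delta-\sigma^2Y^{-2}\bigr)\quad\text{on }C_c^\infty(\Omega).
\]
The right side of \eqref{upper} is continuous in $s$, so it suffices to bound $N^<$. By exhaustion, we may assume that $\Omega$ is a finite union of geodesic balls.

\subsection{Low energies}

\begin{lemma}\label{low}
There are absolute constants $C,c>0$ such that, for $d\ge4$ and $\alpha\ge1$,
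\[
N^<\le Ce^{-c\alpha^{2/3}}\,C_d\Vol_1(\Omega)s^d .
\]
\end{lemma}

\begin{proof}
Apply \eqref{FLS} in $X$, with the negative part of the vertical Dirichlet operator $-\partial_Y^2-\sigma^2Y^{-2}$ as the potential. By dilation, it is enough to consider one vertical interval $(1,e^\ell)$. Its contribution to the volume is $(1-e^{-n\ell})/n$.

If $-\varkappa_i^2$ is the $i$th negative eigenvalue on this interval, then $s^2$ is the $i$th Dirichlet eigenvalue of $-\partial_t^2+\varkappa_i^2e^{2t}$ on $(0,\ell)$. Bound the potential from below by $\varkappa_i^2$, or by its tangent line at the point where it equals $s^2$. This gives, respectively,
\[
\frac{\varkappa_i^2}{s^2}\le1-\frac{\pi^2}{\ell^2s^2},\qquad\log\frac s{\varkappa_i}\ge a_i(2s^2)^{-1/3}.
\]
Since $a_i\gtrsim i^{2/3}$, the geometric mean of these two bounds yields
\[
(\varkappa_i/s)^n\le e^{-c(i\alpha)^{2/3}}e^{-c\alpha^2/(n\ell)^2}\lesssim e^{-c(i\alpha)^{2/3}}(1-e^{-n\ell}).
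\]
Sum over $i$, and use $nC_n/(sC_d)\lesssim\alpha$.
\end{proof}

\subsection{Decomposition into horospherical slabs}

Since $\Psi(\alpha)\to0$ as $\alpha\to\infty$, Lemma~\ref{low} proves \eqref{upper} for $\alpha\ge\alpha_1(\varepsilon)$. We now assume that $\alpha\le\alpha_1$. Implicit constants depend only on $\alpha_1$.

Put $Y_0=\sigma/\sqrt d$, so that $Y_0\gtrsim d$. Take a uniformly shifted grid of spacing $L/d$ in $\log Y$, with $L$ large. Choose a partition $\sum\theta_k(\log Y)^2=1$ in which $\theta_k$ is the indicator of the $k$th grid interval, smoothed over a distance $1/Y_0$. By the IMS formula, $N^<$ is at most the sum over the resulting slabs of the indices of
\[
-\Delta-\sigma^2Y^{-2}-\beta_0,\qquad\beta_0=Y^{-2}\sum_k\theta_k'^2 .
\]

Dilate a slab so that its lower grid height becomes $Y_0$, and write $r=Y$. On the slab, $Y=Y_0(1+O(L/d))$. Put
\[
q=d-\sigma^2Y^{-2}-\beta_0 ,
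\]
and extend $q$ by constants. Then $|q|\lesssim L$. Let $\mathsf d=Y_0\operatorname{dist}(\log Y,\text{grid})$. The function $\beta_0$ is bounded and supported in $\{\mathsf d\lesssim1\}$.

The potential $-\sigma^2Y^{-2}$ has slope $2\alpha(1+o(1))$ and second derivative $O(\alpha^2/d)$. Here and below, $o(\cdot)$ refers to $d\to\infty$ with $L$ fixed. Hence
\begin{gather*}
|q(r+h)-q(r)|\lesssim1+|h|,\qquad\osc\lesssim\alpha+\langle\mathsf d\rangle^{-3},\\
|q(r+h)-q(r)-2\alpha h|\lesssim\bigl(o(\alpha)+\langle\mathsf d\rangle^{-3}\bigr)\langle h\rangle^4 .
\end{gather*}
The oscillation of $\omega$ has Gaussian tails, and $\omega_*\to\min\omega$ in probability as $M\to\infty$. So \eqref{bridge} gives
\[
\Theta_M\le\Psi(\alpha)+\epsilon_M\alpha+o(\alpha)+C\langle\mathsf d\rangle^{-3},
\]
where $\epsilon_M\to0$ as $M\to\infty$. The constant $C$ is independent of $L$ and $M$. Also
\[
\varrho\le C_d\sigma^dY^{-d}\bigl(1+C\langle\mathsf d\rangle^{-3}\bigr).
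\]

Apply Proposition~\ref{flat} to each slab, with $1/L$ in place of $\varepsilon$. A point lies in two slabs only if $\mathsf d\lesssim1$. For each point, the average of $\langle\mathsf d\rangle^{-3}$ over the shift is $\lesssim d/(LY_0)\lesssim\alpha/L$. Finally, $(\sigma/s)^d=1+o(\alpha)$. Summing over the slabs and averaging over the shift, we obtain
\[
N^<\le C_d\Vol_1(\Omega)s^d\,\bigl(\Psi(\alpha)+C\alpha/L+C\epsilon_M\alpha+o(\alpha)\bigr).
\]
On $(0,\alpha_1]$ we have $1-\Psi(\alpha)\gtrsim\alpha$. Choosing $L$, then $M$, then $d$ large proves \eqref{upper}.

\subsection{Large balls, and proofs of Theorem~\ref{main} and its corollary}

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to prove \eqref{lower}. Let $\varkappa_1>\varkappa_2>\cdots$ be the positive numbers for which $s^2$ is a Dirichlet eigenvalue of $-\partial_t^2+\varkappa^2e^{2t}$ on $\R_+$.

In $B_R$, spherical harmonics of degree $l$ lead to the radial operator
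\[
-\partial_r^2+\frac{\nu_l^2-1/4}{\sinh^2r},\qquad\nu_l=l+\frac{d-2}2 .
\]
Put $t=R-r$ and use test functions with compact support in $t$. For fixed $\varkappa<\varkappa_i$ and large $R$, this operator has at least $i$ eigenvalues below $s^2$ whenever $\nu_l\le\varkappa\sinh R$. The number of such harmonics is asymptotic to $C_n|\mathbb S^n|(\varkappa\sinh R)^n$, while $\Vol_1(B_R)\sim|\mathbb S^n|\sinh^nR/n$. So the left side of \eqref{lower} is at least
\[
\mathcal H=\frac{nC_n}{sC_d}\sum_i(\varkappa_i/s)^n .
\]

Put $t_i=\log(s/\varkappa_i)$ and
\[
g(t)=\frac s\pi\int_0^t(1-e^{-2u})^{1/2}du .
\]
We apply Olver's turning point theorem \cite[Chapter~11, \S\S3 and 6]{Olver} to the equation $\phi''=s^2(e^{2u}-1)\phi$. Its error-control function has finite variation on $\R$. Hence, for large $s$ and uniformly in $i$,
\[
g(t_i)=\frac2{3\pi}a_i^{3/2}+O(1/s)=i-\frac14+O(1/i+1/s).
\]
Define $p$ by $p(g(t))=e^{-nt}$. Since $g$ is convex and increasing, $p$ is convex and decreasing. Moreover,
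\[
\int_0^\infty p=\frac{sC_d}{nC_n}=\frac{1+o(1)}{\sqrt{2\pi}\,\alpha},\qquad\mathcal H=\frac{\sum_ip(g(t_i))}{\int_0^\infty p}.
\]

It is enough to check \eqref{lower} along sequences with $d\to\infty$ on which $\alpha$ converges in $[0,\infty]$.

If $\alpha\to\infty$, the right side of \eqref{lower} is eventually negative.

If $\alpha\to\alpha_0\in(0,\infty)$, then $nt_i\to2^{-1/3}a_i\alpha_0^{2/3}$ for each $i$. Fatou's lemma and \eqref{Psi} give $\liminf\mathcal H\ge\Psi(\alpha_0)$.

If $\alpha\to0$, then $p\to1$ locally uniformly. Fix $\delta>0$. There is $I$ such that eventually $g(t_i)\le i-1/4+\delta$ for all $i\ge I$. Put $c=I-1/4+\delta$. The trapezoidal inequality for convex functions gives
\[
\sum_ip(g(t_i))\ge I-1+\tfrac12p(c)+\int_c^\infty p-o(1)=\int_0^\infty p-\tfrac14-\delta-o(1).
\]
Since $\delta$ is arbitrary,
\[
1-\mathcal H\le\bigl(\sqrt{\pi/8}+o(1)\bigr)\alpha=(1+o(1))(1-\Psi(\alpha)).\qedhere
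\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Put $u=(1-\varepsilon)(1-\Psi(\alpha_k))$, and apply \eqref{upper} at $s=s_k$. This gives
\[
\Bigl(\frac k{C_d\Vol_\kappa(\Omega)}\Bigr)^{1/d}\le s_k(1-u)^{1/d}\le s_k-\frac{s_ku}d .
\]
Since $s_k/d=\kappa\sqrt d/\alpha_k$, this is the claim.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Atkinson} F.~V. Atkinson, \emph{Discrete and Continuous Boundary Problems}, Academic Press, 1964.
\bibitem{DZ} G. Dai and L. Zhao, P\'olya's conjecture for hyperbolic balls and Berezin--Li--Yau type inequalities, arXiv:2611.13910.
\bibitem{FLPS} N. Filonov, M. Levitin, I. Polterovich and D.~A. Sher, P\'olya's conjecture for Euclidean balls, \emph{Invent. Math.} 234 (2023), 129--169.
\bibitem{FLS} R.~L. Frank, E.~H. Lieb and R. Seiringer, Number of bound states of Schr\"odinger operators with matrix-valued potentials, \emph{Lett. Math. Phys.} 82 (2007), 107--116.
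\bibitem{ILW} A. Ilyin, A. Laptev and T. Weinmann, Lieb--Thirring inequalities on manifolds with constant negative curvature, arXiv:2305.10189.
\bibitem{LW} A. Laptev and T. Weidl, Sharp Lieb--Thirring inequalities in high dimensions, \emph{Acta Math.} 184 (2000), 87--111.
\bibitem{LiYau} P. Li and S.-T. Yau, On the Schr\"odinger equation and the eigenvalue problem, \emph{Comm. Math. Phys.} 88 (1983), 309--318.
\bibitem{Louchard} G. Louchard, Kac's formula, L\'evy's local time and Brownian excursion, \emph{J. Appl. Probab.} 21 (1984), 479--499.
\bibitem{Olver} F.~W.~J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{Polya} G. P\'olya, On the eigenvalues of vibrating membranes, \emph{Proc. London Math. Soc.} 11 (1961), 419--433.
\bibitem{SU} H. Schulz-Baldes and L. Urban, Space versus energy oscillations of Pr\"ufer phases for matrix Sturm--Liouville and Jacobi operators, arXiv:1907.11494.
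\bibitem{TW} Q. Tang and Z. Wang, Strict Dirichlet P\'olya inequality for simply connected planar domains, arXiv:2610.13139.
\bibitem{Voiculescu} D. Voiculescu, Some results on norm-ideal perturbations of Hilbert space operators, \emph{J. Operator Theory} 2 (1979), 3--37.
\bibitem{WX} Y. Wang and H. Xie, Improved Berezin--Li--Yau bounds for Dirichlet eigenvalues via Fourier coupling and frequency concentration, arXiv:2611.01741.
\end{thebibliography}

\end{document}
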